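\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,fullpage,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\BV}{\mathbb V}
\newcommand{\BD}{\mathbb D}
\newcommand{\BH}{\mathbb H}
\newcommand{\Ai}{\mathbf A}
\newcommand{\OO}{\mathcal O}
\newcommand{\GG}{\mathcal G}
\newcommand{\LL}{\overline{\mathcal L}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}
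\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}
\begin{document}
\title{Heights of Special Points on Unitary Shimura Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give an exact formula for the height of every special point on a unitary Shimura variety of signature $(n,1)$, for an arbitrary CM extension and an arbitrary integral Hermitian lattice. Its terms are the logarithmic derivative of the quadratic $L$-function of the CM field of the point, discriminants, and one elementary $p$-adic integral for each finite place. For small CM points it gives Guo's formula without the hypotheses on the fields and on the type of the lattice. The same method applies to GSpin Shimura varieties. The proof rests on a formula for the $p$-adic norm of the Hodge line in terms of the Hodge--Tate period.
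\end{abstract}

\begingroup
\small
\tableofcontents
\endgroup

\section{Introduction}

In this paper we find the height of every special point on a unitary Shimura variety of signature $(n,1)$. Guo \cite{Guo} has done this for the small CM points, under restrictions on the CM extension and the lattice. We remove these restrictions and let the CM field of the point be arbitrary. The new ingredient expresses the $p$-adic norm on the Hodge line bundle as an integral over the lattice. It applies equally to GSpin Shimura varieties.

\subsection{Modular heights of special points}\label{intro heights}

Let $E$ be any CM field and $F$ its maximal totally real subfield; $F=\Q$ is allowed. Fix an embedding $\iota:E\to\C$. Let $V$ be a Hermitian space over $E$ of dimension $n+1\ge2$, with signature $(n,1)$ at $\iota$ and $(n+1,0)$ at the remaining archimedean places, and put $q(y)=\langle y,y\rangle$. For an extension of number fields, $\fd$ denotes the different and $d$ the absolute norm of the discriminant.

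Let $\Lambda\subset V$ be any $\OO_E$-lattice with $q(\Lambda)\subset\OO_F$, and let $U$ be its stabilizer. We write $\Lambda^\vee$ for the Hermitian dual, and $\Lambda^\#=\fd_{E/F}^{-1}\Lambda^\vee$ for the dual under $\Tr_{E/F}\langle\ ,\ \rangle$. Section~\ref{bundle subsection} defines the metrized Hodge line bundle $\LL$ on the Shimura variety $X_U$ in this generality. The height of a point $x$ defined over $k\supset E$ is $h_{\LL}(x)=\widehat{\deg}(\LL_x)/[k:E]$. The setting of \cite{Guo} is the case where $\Lambda^\vee$ is the standard lattice of that paper. There $\LL$ is the line bundle on the Rapoport--Smithling--Zhang model used by Guo, by Proposition~\ref{RSZ comparison}.

A point $x\in X_U(\C)$ is represented by a negative line $z_x\subset V\otimes_{E,\iota}\C$ and a lattice $\Lambda_x$ in the genus of $\Lambda$. Let $W\subset V$ be the smallest $E$-subspace whose complexification contains $z_x$. It is an irreducible Hodge structure of K3 type. By \cite{Zar}, the point $x$ is special exactly when the endomorphism algebra $K\supset E$ of this Hodge structure is a CM field with $\dim_KW=1$. Assume this. Let $K_0$ be the maximal totally real subfield of $K$, and $L_f(s,\eta_K)$ the finite $L$-function of the quadratic character of $K/K_0$. There is a unique $K$-Hermitian norm $q_K:W\to K_0$ with $q=\Tr_{K_0/F}\circ q_K$. The point is a \emph{small CM point} if $K=E$.

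Let $u$ be a place of $K_0$ above a prime $p$. Write $N_u$ for its residue cardinality and $d_u$ for the exponent of $u$ in the discriminant of $K/K_0$. Put $\chi_u=1,-1,0$ according as $u$ is split, inert or ramified in $K$. For $y\in V\otimes_\Q\Q_p$, put
\begin{equation*}
 o_u(y)=\ord_u(\fd_{K_0/F})+\ord_u q_K(\pr_Wy),
\end{equation*}
where $\pr_W$ is the orthogonal projection. If $u$ is inert, the finite values of $o_u$ all have one parity, and we call $u$ \emph{even} or \emph{odd} accordingly. Define
\begin{equation}\label{cutoff}
 t_u=\begin{cases}
 +\infty,&u\text{ split},\\
 -2/(N_u+1),&u\text{ inert and even},\\
 -1,&u\text{ inert and odd},\\
 -d_u,&u\text{ ramified},
 \end{cases}
\end{equation}
and
\begin{equation}\label{local term}
 a_u(x)=\frac{2\chi_u}{N_u-\chi_u}-d_u-\int_{\Lambda_x^\#\otimes\Z_p}\min\{o_u(y),t_u\}\dd y.
\end{equation}
Throughout the paper, an integral over a $p$-adic lattice is taken for the Haar measure of total mass one.

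\begin{theorem}\label{main theorem}
For every $E/F$, every $\Lambda$ as above and every special point $x$ of $X_U$,
\begin{equation*}
 h_{\LL}(x)=\frac1{[K:E]}\left(-2\frac{L_f'(0,\eta_K)}{L_f(0,\eta_K)}-\log(d_{K/K_0}d_{K_0/F})+\sum_{u\nmid\infty}a_u(x)\log N_u\right)+\log d_{E/F}.
\end{equation*}
All but finitely many of the $a_u(x)$ are zero.
\end{theorem}

The lattice $W\cap\Lambda_x$ need not be stable under $\OO_K$, nor invertible over any order. Lemma~\ref{explicit terms} rewrites the nonsplit terms as finite sums involving only lattice indices. For small CM points the integrals can be evaluated in closed form.

\begin{corollary}\label{small corollary}
Let $x$ be a small CM point. For a finite place $v$ of $F$, let $c_v$ be the valuation of $q$ at a generator of $W_v\cap\Lambda_{x,v}$. Then, for every $E/F$ and every $\Lambda$,
\begin{equation*}
 h_{\LL}(x)=-2\frac{L_f'(0,\eta_E)}{L_f(0,\eta_E)}+\sum_{v\nmid\infty}\alpha_v(c_v)\log N_v,
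\end{equation*}
where
\begin{equation}\label{NT function}
 \alpha_v(c)=c-\frac{(1-\chi_v)(1-N_v^{-c})}{(N_v-\chi_v)(1-N_v^{-1})}.
\end{equation}
\end{corollary}

Guo \cite[Theorem~1.1]{Guo}, extending the case $c_v=0$ in \cite[Theorem~1.1]{Guo2}, proves this identity under the following hypotheses. The field $E$ is Galois over $\Q$ or contains an imaginary quadratic field. The places above $2$ split in $E/F$, and the places ramified over $\Q$ are unramified in $E/F$. The lattice is standard, that is, self-dual at unramified places and $\varpi_{E_v}$-modular or almost $\varpi_{E_v}$-modular at ramified places. For $F=\Q$ there is a further condition on $W$. The corollary needs none of these, and in particular it covers wildly ramified places. The Northcott property for small CM cycles in \cite[Corollary~1.2]{Guo} also extends.

\begin{corollary}\label{Northcott}
For every real number $B$, only finitely many special points $x$ of $X_U$ satisfy $h_{\LL}(x)\le B$.
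\end{corollary}

The functions \eqref{NT function} go back to Nakkajima--Taguchi \cite{NT}, who computed the Faltings heights of CM elliptic curves with non-maximal orders. Mocz \cite{Mocz} studies the analogous variation in higher dimension by integral $p$-adic Hodge theory. For maximal orders, heights of CM cycles are computed by Yuan--Zhang \cite{YZ} on quaternionic Shimura curves, and by Bruinier--Howard--Kudla--Rapoport--Yang \cite{BHKRY} on unitary Shimura varieties over imaginary quadratic fields. Andreatta--Goren--Howard--Madapusi Pera \cite{AGHMP} treat big CM cycles on GSpin Shimura varieties, up to contributions from bad primes. The papers \cite{AGHMP,YZ} prove the averaged Colmez formula, which is our global input. Most recently, Guo--Zhao \cite{GZ} use Breuil--Kisin--Fargues modules to attach a canonical height to a CM torus. They show that it gives the height of a special point on any Shimura variety up to an error logarithmic in the discriminant and the level. For the varieties considered here, Theorem~\ref{main theorem} evaluates this error exactly.

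There is a parallel statement for GSpin Shimura varieties. Let $(V,q)$ be a quadratic space over $\Q$ of signature $(n,2)$, and let $\Lambda$ be any lattice with $q(\Lambda)\subset\Z$, with dual $\Lambda^\#$. For a special point $x$, let $W$ be the smallest rational subspace whose real span contains the negative plane. Define $K$, $q_K$ and $a_u(x)$ as before, with $F=\Q$. Let $\overline\omega$ be the tautological line bundle with the metric $\|s\|^2=|(s,\bar s)|$. Its integral structure is pulled back from self-dual lattices as in \cite[Section~4]{AGHMP}; see Section~\ref{proof subsection}.

\begin{theorem}\label{GSpin theorem}
For every special point $x$ of the GSpin Shimura variety of $\Lambda$, defined over a number field $k$,
\begin{equation*}
 \frac{\widehat{\deg}(\overline\omega_x)}{[k:\Q]}=\frac1{[K:\Q]}\left(-2\frac{L_f'(0,\eta_K)}{L_f(0,\eta_K)}-\log(d_{K/K_0}d_{K_0/\Q})+\sum_{u\nmid\infty}a_u(x)\log N_u\right).
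\end{equation*}
\end{theorem}

\subsection{An integral formula for the Hodge line}

Both height formulas come from a local statement in which complex multiplication plays no role. Let $C=\C_p$, with valuation $\nu$ normalized by $\nu(p)=1$. Let $(\BV,Q)$ be a nondegenerate quadratic space over $\Q_p$, and put $(y,y')=Q(y+y')-Q(y)-Q(y')$. Let $\Xi\subset\BV\otimes B_{\mathrm{dR}}$ be a self-dual $B_{\mathrm{dR}}^+$-lattice in relative position $(1,0,\dots,0,-1)$ to $\BV\otimes B_{\mathrm{dR}}^+$. The de Rham comparison theorem attaches such a pair to a $p$-adic point of either Shimura variety. The pair determines a line $Cz\subset\BV\otimes C$, its Hodge--Tate period.

For a lattice $T\subset\BV$, the Breuil--Kisin--Fargues module of $(T,\Xi)$ gives an integral structure on the inverse Hodge line. We record it by a real number $\lambda(T)$, defined in \eqref{lambda rho}. We call $T$ \emph{self-dual} if $Q(T)\subset\Z_p$ and $(\ ,\ )$ is perfect on $T$. An \emph{enlargement} of $(\BV,\Xi)$ is a nondegenerate space $\BV\perp\BV'$ with the lattice $\Xi\oplus(\BV'\otimes B_{\mathrm{dR}}^+)$.

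\begin{theorem}\label{local theorem}
Let $p$ be any prime. There is a constant $\tau\in\mathbb R\cup\{+\infty\}$, depending only on $(\BV,Q,\Xi,z)$, such that for every self-dual lattice $T$ in every enlargement,
\begin{equation*}
 \lambda(T)=\frac1{p-1}-\int_T\min\{\nu((y,z)),\tau\}\dd y.
\end{equation*}
\end{theorem}

Thus the logarithm of the $p$-adic norm on the Hodge line is a truncated Mahler measure of the linear form $(\,\cdot\,,z)$, and the truncation is constant along a Hecke orbit. We evaluate $\tau$ only in the CM case, where it gives the numbers \eqref{cutoff}. For one-dimensional formal $p$-divisible groups, Fargues \cite{Far} relates valuations of Hodge--Tate periods to valuations of torsion points by integral formulas. Our proof uses a relation of the same kind, for a formal group which need not be $p$-divisible.

\subsection{Idea of proof and organization}

Guo's proof compares an analytic and an arithmetic generating series. Ours uses no generating series, and it does not extend the arithmetic Siegel--Weil formula of \cite{Guo}. Instead, we compare the Hodge line at $x$, one place at a time, with a line built from abelian varieties with multiplication by $\OO_K$.

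Section~\ref{local section} is local. From the Breuil--Kisin--Fargues module of $T$ we construct a one-dimensional formal group, modelled on the formal Brauer group of Artin--Mazur \cite{AM}. Counting its torsion points in a disc in two ways gives the integral formula, with a truncation that might depend on $T$. Passing between neighboring lattices in the sense of Kneser \cite{Kne} shows that it does not. In the CM case one lattice of rank four then suffices to find the truncation.

Section~\ref{global section} defines $\LL$, identifies it with Guo's line bundle, and deduces the height for a maximal order from \cite{YZ}. Section~\ref{comparison section} sums the local differences and proves the global statements.

\section{Local norms on the Hodge line}\label{local section}

This section proves Theorem~\ref{local theorem} and makes it explicit in the CM case. The outcome used later is Proposition~\ref{CM local}. The prime $p$ is fixed and may be $2$.

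\subsection{Notation and normalizations}

Let $\fm$ be the maximal ideal of $\OO_C$. Let $C^\flat\supset\OO^\flat\supset\fm^\flat$ be the tilt, with the surjective multiplicative map $a\mapsto a^\sharp$ to $C$. Put $\Ai=W(\OO^\flat)$, with Frobenius $\varphi$ and Fontaine's map $\theta:\Ai\to\OO_C$. For a compatible system $\epsilon$ of primitive $p$-power roots of unity, put $\mu=[\epsilon]-1$ and $\xi=\mu/\varphi^{-1}(\mu)$. Then $\ker\theta=\xi\Ai$. We abbreviate $B_{\mathrm{dR}}^+$ to $B^+$, and use a subscript for extension of scalars. The element $\varphi^{-1}(\mu)$ is a unit of $B^+$, and
\begin{equation}\label{theta values}
 \theta(\varphi^r(\xi))=p,\qquad\theta(\varphi^r(\mu)/\mu)=p^r\qquad(r\ge1).
\end{equation}
By \cite[Lemma~3.23]{BMS}, an element of $\Ai$ killed by $\theta\varphi^r$ for all $r\ge0$ is divisible by $\mu$. Hence
\begin{equation}\label{holomorphy}
 \Ai=\{a\in\Ai[1/\mu]:\varphi^r(a)\in B^+\text{ for all }r\ge0\}.
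\end{equation}

A Breuil--Kisin--Fargues module is here a finite free $\Ai$-module $M$ with a $\varphi$-linear isomorphism $M[1/\xi]\simeq M[1/\varphi(\xi)]$. By a theorem of Fargues \cite[Lemma~4.26 and Theorem~4.28]{BMS}, these are equivalent to pairs $(T,\Xi)$, where $T$ is a lattice in a finite-dimensional $\Q_p$-space $\BV$ and $\Xi$ is a $B^+$-lattice in $\BV\otimes B_{\mathrm{dR}}$. The correspondence satisfies $M[1/\mu]=T\otimes\Ai[1/\mu]$, compatibly with $\varphi$, and $M\otimes B^+=\Xi$. We write $M(T)$ for the module when $\Xi$ is understood. By \eqref{theta values}, $\varphi^r$ carries a basis of $M(T)$ to a basis of $\Xi$ for each $r\ge0$. So \eqref{holomorphy} gives
\begin{equation}\label{module description}
 M(T)=\{m\in T\otimes\Ai[1/\mu]:\varphi^r(m)\in\Xi\text{ for all }r\ge0\}.
\end{equation}

\begin{lemma}\label{tensor lemma}
Let $k/\Q_p$ be finite. If $\OO_k$ acts on $(T,\Xi)$, then $M(T)$ is free over $\OO_k\otimes_{\Z_p}\Ai$. On such pairs, $M$ commutes with $\otimes_{\OO_k}$ and $\Hom_{\OO_k}$.
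\end{lemma}
\begin{proof}
Let $\varpi$ be a uniformizer. By \eqref{module description}, $M(T)/\varpi$ embeds in $(T/\varpi)\otimes C^\flat$, and it spans this module. It is therefore free over the product of valuation rings $(\OO_k/\varpi)\otimes\OO^\flat$, of rank equal to the $\OO_k$-rank of $T$. Lifts of a basis generate $M(T)$ by Nakayama's lemma, and form a basis by comparison of $\Ai$-ranks. Tensor products and Hom modules over $\OO_k\otimes\Ai$ are thus again Breuil--Kisin--Fargues modules, and they have the expected pairs.
\end{proof}

From now on we assume
\begin{equation}\label{one pole}
 \xi\BV_{B^+}\subset\Xi,\qquad(\Xi+\BV_{B^+})/\BV_{B^+}\text{ has length one}.
\end{equation}
Then $\xi\Xi\subset\BV_{B^+}$, and $\theta(\xi\Xi)$ is a line in $\BV_C$. Fix a generator $z$ of this line. By \eqref{holomorphy}, $M(T)\subset\mu^{-1}T_\Ai$. We will also use the larger module
\begin{equation*}
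 M^+(T)=\{m\in\mu^{-1}T_\Ai:m\in\Xi+\BV_{B^+},\ \varphi^r(m)\in\Xi\text{ for all }r\ge1\},
\end{equation*}
which contains $M(T)+\varphi^{-1}M(T)$. For $m\in M^+(T)$ and $r\ge0$, define $\res_r(m)\in C$ by
\begin{equation*}
 \theta(\mu\,\varphi^r(m))=\res_r(m)\,z.
\end{equation*}
The following rules are immediate for $m\in M(T)$, with the convention $\res_{-1}(m)=0$:
\begin{equation}\label{residue rules}
 \begin{gathered}
 \res_r([a]m)=(a^\sharp)^{p^r}\res_r(m),\qquad\res_r(\varphi^{-1}m)=\res_{r-1}(m),\\
 \nu(\res_r(m))\ge-r-O(1).
 \end{gathered}
\end{equation}
Our two invariants are
\begin{equation}\label{lambda rho}
 \lambda(T)=\min_{m\in M(T)}\nu(\res_0(m)),\qquad\rho(T)=\inf_{m\in M(T),\ r\ge0}\nu(\res_r(m))\in\mathbb R\cup\{-\infty\}.
\end{equation}

\subsection{A formal group and its torsion points}

No quadratic form is needed in this subsection. Fix $T$, and put $M=M(T)$ and $M^0=\ker(\res_0|_M)$. Choose $f\in M$ with $\nu(\res_0(f))=\lambda(T)$, and put $c_r=\res_r(f)$. For $m\in M$, consider the series
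\begin{equation*}
 \ell_m(X)=\sum_{r\ge0}\res_r(m)X^{p^r},
\end{equation*}
which converges on $\fm$. If $m\in M^0$, then $\mu m\in\xi T_\Ai$. Thus $\varphi(m)\in\mu^{-1}T_\Ai$, and $\varphi(m)\in M$ by \eqref{module description}. From \eqref{residue rules} we get
\begin{equation}\label{log rules}
 \ell_{[a]m}(X)=\ell_m(a^\sharp X)\quad(m\in M),\qquad\ell_m(X)=\ell_{\varphi(m)}(X^p)\quad(m\in M^0).
\end{equation}

\begin{lemma}\label{formal group}
The series $\ell_f/c_0$ is the logarithm of a formal group law $\GG$ over $\OO_C$. For each $m\in M$ there is a unique $\gamma_m\in X\OO_C[[X]]$ with $\ell_f\circ\gamma_m=\ell_m$. Moreover, $\rho(T)=\inf_r\nu(c_r)$.
\end{lemma}
\begin{proof}
Every $m\in M$ has the form $[a]f+m'$ with $a\in\OO^\flat$ and $m'\in M^0$. Then $\ell_m(X)=\ell_f(a^\sharp X)+\ell_{\varphi(m')}(X^p)$. Iterating, we obtain
\begin{equation}\label{expansion}
 \ell_m(X)=\sum_{j\ge0}\ell_f(b_jX^{p^j}),\qquad b_j\in\OO_C.
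\end{equation}
This proves the last assertion. For $m=\varphi(\xi f)$ we have $\res_r(m)=pc_{r+1}$, so \eqref{expansion} becomes
\begin{equation*}
 pc_{r+1}=\sum_{i=0}^rc_i\,b_{r-i}^{p^i}.
\end{equation*}
This is the recursion for the logarithm of Hazewinkel's universal $p$-typical formal group law over $\Z[v_1,v_2,\dots]$ \cite[Section~15.2]{Haz}, specialized at $v_{j+1}=b_j$. Hence $\GG$ exists. For general $m$, the series $\gamma_m$ is the sum in $\GG$ of the monomials $b_jX^{p^j}$ in \eqref{expansion}.
\end{proof}

The basic example is $(T,\Xi,z)=(\Z_p,\xi^{-1}B^+,1)$. Here $M=\mu^{-1}\Ai$, and $f=\mu^{-1}$ gives the series $\ell_0(X)=\sum_rX^{p^r}/p^r$. Its formal group $\GG_0$ is isomorphic to $\widehat{\mathbb G}_m$ through the Artin--Hasse exponential. For general $T$, an element $y\in T^*=\Hom(T,\Z_p)$ maps $M$ to $\mu^{-1}\Ai$. Applying Lemma~\ref{formal group} in the basic example to $y(f)$, we obtain $\phi_y=\gamma_{y(f)}\in X\OO_C[[X]]$ with
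\begin{equation}\label{characters}
 \ell_0\circ\phi_y=y(z)\,\ell_f.
\end{equation}
So $\phi_y$ is a homomorphism $\GG\to\GG_0$, and it is additive in $y$.

\begin{lemma}\label{separation}
If $x\in\fm$ and $\phi_y(x)=0$ for all $y\in T^*$, then $x=0$.
\end{lemma}
\begin{proof}
We describe points of $\GG$ by elements of $M$, solve a Frobenius equation in the basic example, and show that the resulting solution lies in $M$. Suppose that $x=a^\sharp$ with $0\ne a\in\fm^\flat$.

\smallskip
\noindent\textbf{Step 1.} For $m=[a]m'\in[a]M$, the series $\gamma_m(X)=\gamma_{m'}(xX)$ converges at $X=1$. Put $\ev(m)=\gamma_m(1)$. This is a homomorphism $[a]M\to\GG(\fm)$, and \eqref{log rules} gives
\begin{equation}\label{ev rules}
 \begin{gathered}
 \ev([ab]f)=(ab)^\sharp\quad(b\in\OO^\flat),\qquad\ev([a]^iM)\subset x^i\OO_C,\\
 \ev(\varphi(m))=\ev(m)\quad(m\in[a]M^0).
 \end{gathered}
\end{equation}

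\smallskip
\noindent\textbf{Step 2.} In the basic example, we claim that any $m\in[a]M$ with $\ev(m)=0$ equals $w-\varphi(w)$ for some $w\in[a]M^0$. Write $m=[ab]f+w_0$ with $w_0\in[a]M^0$. By \eqref{ev rules}, $\ev(w_0)=\ev(\varphi(w_0))$ is divisible by $x^p$. Its inverse in the formal group is $(ab)^\sharp$, so $a^p$ divides $ab$. Therefore
\begin{equation*}
 m-(w_0-\varphi(w_0))=[ab]f+\varphi(w_0)
\end{equation*}
lies in $[a]^pM$, and it is killed by $\ev$. Repeat the argument with $a^p,a^{p^2},\dots$ in place of $a$. This gives $w_i\in[a]^{p^i}M^0$. Here $M^0=\varphi^{-1}(\mu)^{-1}\Ai$, and $\Ai$ is $[a]$-adically complete. So $w=\sum_iw_i$ converges, and the claim follows.

\smallskip
\noindent\textbf{Step 3.} Return to $T$. The hypothesis says that $\ev([a]y(f))=0$ in $\GG_0$ for every $y$. Applying Step~2 to a basis of $T^*$, we find
\begin{equation*}
 [a]f=w-\varphi(w),\qquad w\in[a]\,\varphi^{-1}(\mu)^{-1}T_\Ai.
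\end{equation*}
Since $\varphi^r([a]f)\in\Xi$, the class of $\mu\varphi^r(w)$ in $R=\BV_{B^+}/\xi\Xi$ does not depend on $r\ge0$. We show that it is zero.

By \eqref{one pole}, $R$ is a finite sum of modules $(\Ai/\xi^i)[1/p]$ with $i\le2$. The image $R_0$ of $T_\Ai$ in $R$ is finitely generated over $\Ai$, so it is $p$-adically separated. By \eqref{theta values}, $\mu/\varphi^r(\mu)\in p^{-2r}\Ai+\xi^2B^+$. Our class therefore lies in $[a]^{p^r}p^{-2r}R_0$ for all $r$. Choose $k$ with $[a]^k\in(p,\xi)$. Then $[a]^{ki}\in(p^{i-1},\xi^2)$ for $i\ge1$. As $p^r/k-2r\to\infty$, the class lies in $\bigcap_ip^iR_0=0$.

Thus $\varphi^r(w)\in\Xi$ for all $r\ge0$. Since $[a]$ is a unit in $B^+$, \eqref{module description} shows that $w\in[a]M^0$. Now \eqref{ev rules} gives $x=\ev(w-\varphi(w))=0$, a contradiction.
\end{proof}

\begin{proposition}\label{integral formula}
Under \eqref{one pole}, every lattice $T$ satisfies
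\begin{equation*}
 \lambda(T)=\frac1{p-1}-\int_{T^*}\min\Bigl\{\nu(y(z)),\ \frac1{p-1}-\rho(T)\Bigr\}\dd y.
\end{equation*}
\end{proposition}
\begin{proof}
We count the zeros of $\ell_f$ in a disc, once by the Newton polygon and once by duality. For $s>0$, put
\begin{equation*}
 \psi(s)=\min_r(\nu(c_r)+p^rs),\qquad\psi_0(s)=\min_r(p^rs-r).
\end{equation*}
These functions are continuous, piecewise linear and strictly increasing. We have $\psi(s)=\lambda(T)+s$ for large $s$, and $\psi(s)\to\rho(T)$ as $s\to0$. Also $\psi_0(\frac1{p-1})=\frac1{p-1}$.

Let $s$ be rational and not a break of $\psi$, and put $D_s=\{x\in C:\nu(x)\ge s\}$. The minimum of $\nu\circ\ell_f$ on $D_s$ is $\psi(s)$. The zeros of $\ell_f$ in $D_s$ are simple, since the derivative of a formal group logarithm is a unit. They form a subgroup $H_s\subset\GG(\fm)$, of order $\psi'(s)$ by the Newton polygon. The maps $\phi_y$ pair $T^*$ with $H_s$, with values in the torsion of $\GG_0(\fm)$, which is $\Q_p/\Z_p$. By Lemma~\ref{separation}, the annihilator of $H_s$ in $T^*$ has index $\psi'(s)$.

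We now identify this annihilator. If $y(z)=0$, then $\phi_y=0$. Otherwise $\phi_y(D_s)$ is a disc $D_{s'}$, and \eqref{characters} gives $\psi_0(s')=\nu(y(z))+\psi(s)$. It also shows that $\phi_y(H_s)$ is the set of all zeros of $\ell_0$ in $D_{s'}$. This set is $\{0\}$ exactly when $s'>\frac1{p-1}$. Hence
\begin{equation}\label{counting}
 \psi'(s)\cdot\vol\Bigl\{y\in T^*:\psi(s)>\frac1{p-1}-\nu(y(z))\Bigr\}=1.
\end{equation}
The volume is monotone in $s$, so \eqref{counting} holds for all real $s>0$ other than the breaks.

The left side of \eqref{counting} is almost everywhere the derivative of the locally Lipschitz function
\begin{equation*}
 s\longmapsto\int_{T^*}\max\Bigl\{\psi(s),\ \frac1{p-1}-\nu(y(z))\Bigr\}\dd y.
\end{equation*}
This function equals $\lambda(T)+s$ for large $s$, and hence for all $s>0$. Let $s$ tend to $0$.
\end{proof}

\subsection{Change of lattice}

Theorem~\ref{local theorem} is now a statement about $\rho(T)$. Call a lattice $T$ \emph{regular} if $M^+(T)=M(T)+\varphi^{-1}M(T)$. By \eqref{residue rules}, all residues of all elements of $M^+(T)$ then have valuation at least $\rho(T)$.

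\begin{lemma}\label{index p}
If $T'$ is regular and $[T:T\cap T']$ divides $p$, then $\rho(T)\ge\rho(T')$.
\end{lemma}
\begin{proof}
Put $T_0=T\cap T'$, and let $m\in M(T)$, with residues $r_i=\res_i(m)$. Let $\bar m$ be the image of $m$ in $(T/T_0)\otimes\Ai[1/\mu]$. If $\bar m=0$, then $m\in M(T')$ and there is nothing to prove. Otherwise the target is $C^\flat$, and $\bar m=a\,\varphi^{-1}(\bar m)$ with $a=\bar m^{1-1/p}$. An element of $M^+(T)$ with zero image in $C^\flat$ lies in $\mu^{-1}(T_0)_\Ai$, and hence in $M^+(T')$.

If $a\in\OO^\flat$, this applies to $m-[a]\varphi^{-1}(m)$. So $\nu(r_i-(a^\sharp)^{p^i}r_{i-1})\ge\rho(T')$ for $i\ge0$, where $r_{-1}=0$. Induction gives $\nu(r_i)\ge\rho(T')$.

If $b=a^{-1}\in\fm^\flat$, it applies to $\varphi^{-1}(m)-[b]m$. So $\nu(r_{i-1}-(b^\sharp)^{p^i}r_i)\ge\rho(T')$ for $i\ge1$, and therefore
\begin{equation*}
 \nu\bigl(r_i-(b^\sharp)^{p^{i+1}+\dots+p^j}r_j\bigr)\ge\rho(T')\qquad(j>i\ge0).
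\end{equation*}
By the estimate in \eqref{residue rules}, the second term tends to $0$ as $j\to\infty$. Again $\nu(r_i)\ge\rho(T')$.
\end{proof}

\begin{corollary}\label{no cutoff}
If $\Xi\supset\BV_{B^+}$, then $\rho(T)=-\infty$ for every $T$.
\end{corollary}
\begin{proof}
Here $M^+(T)=M(T)$, so every lattice is regular. By Lemma~\ref{index p}, $\rho$ is constant. But $\rho(pT)=\rho(T)+1$.
\end{proof}

\begin{lemma}\label{regular lemma}
In the situation of Theorem~\ref{local theorem}, every self-dual lattice $T$ is regular.
\end{lemma}
\begin{proof}
We may rename the enlargement $(\BV,\Xi)$. By Lemma~\ref{tensor lemma}, the bilinear form is perfect on $M=M(T)$, and $Q(M)\subset\Ai$ by \eqref{holomorphy}. The free module $M'=\varphi^{-1}M$ has the same two properties. Applying $\varphi^{-1}$ to \eqref{module description} shows that $M'=M^+(T)\cap\BV_{B^+}$. Since $\varphi^{-1}(\mu)$ is a unit of $B^+$, we have $M'\otimes B^+=\BV_{B^+}$. Thus $M'/\xi$ is an $\OO_C$-lattice in $\BV_C$.

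Choose $e\in M'$ lifting a generator of $Cz\cap(M'/\xi)$, and $e_1\in\xi\Xi$ with $\theta(e_1)=\theta(e)$. Then $Q(e_1)\in\xi^2B^+$, so $Q(e)=\xi c$ with $c\in\Ai$. There is $e'\in M'$ with $(e,e')=1$. After replacing $e$ by $e-\xi ce'$, we have $Q(e)\in\xi^2\Ai$. Write $e=e_1+\xi e_2$ with $e_2\in\BV_{B^+}$. Comparing the values of $Q$ gives $(e_1,e_2)\in\xi B^+$. So $e_2$ lies in the dual of $\BV_{B^+}+\xi^{-1}B^+e_1=\BV_{B^+}+\Xi$, and this dual is $\BV_{B^+}\cap\Xi$. Therefore $\xi^{-1}e\in\Xi$. By \eqref{theta values} and \eqref{module description}, $\xi^{-1}e\in M$.

If $m\in M^+(T)$, then $\xi m\in M'$ and $\theta(\xi m)\in Cz$. Hence $\xi m\in\Ai e+\xi M'$, and $m\in M+M'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local theorem}]
The form identifies $T$ with $T^*$. By Proposition~\ref{integral formula}, it suffices to show that $\rho$ has the same value on all self-dual lattices.

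First let $T\ne T'$ be self-dual lattices in one enlargement. Choose $y_0\in T'\setminus T$ with $py_0\in T$, and put
\begin{equation*}
 T_0=\{y\in T:(y,y_0)\in\Z_p\},\qquad T''=T_0+\Z_py_0.
\end{equation*}
The form $Q$ is integral on $T''$, and $T_0$ has index $p$ in both $T$ and $T''$. So $T''$ is self-dual. Lemmas~\ref{index p} and~\ref{regular lemma}, applied in both directions, give $\rho(T)=\rho(T'')$. Since $T''\cap T'$ strictly contains $T\cap T'$, induction gives $\rho(T)=\rho(T')$.

Next let $T_i\subset\BV\perp\BV_i$ be self-dual, for $i=1,2$. Enlarge the first space by the second, and the second by the first. The two results are isomorphic enlargements of $(\BV,\Xi)$. An added summand contributes only zero residues, so $\rho(T_1)=\rho(T_1\perp T_2)=\rho(T_2\perp T_1)=\rho(T_2)$.
\end{proof}

\subsection{The truncation in the CM case}

In this subsection only, $K_0$ is a finite extension of $\Q_p$, with ramification index $e$, residue cardinality $N$, uniformizer $\varpi$, valuation $\ord$ and different exponent $\delta$. Let $K$ be a quadratic \'etale $K_0$-algebra, with splitting symbol $\chi$ and discriminant exponent $d$. Let $W$ be a free $K$-module of rank one with a nondegenerate Hermitian norm $\tilde q:W\to K_0$, and put $Q=\Tr_{K_0/\Q_p}\circ\tilde q$.

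A $\Q_p$-algebra map $\sigma:K\to C$ gives an idempotent $e_\sigma\in K\otimes_{\Q_p}B^+$. Let $\Xi_\sigma$ be obtained from $W_{B^+}$ by multiplying the $\sigma$-component by $\xi^{-1}$ and the $\bar\sigma$-component by $\xi$. We write $\lambda_\sigma$ for the function $\lambda$ of $(W,\Xi_\sigma)$ and its enlargements. Differences of its values do not depend on the choice of $z$. On an enlargement put $o(y)=\delta+\ord\tilde q(\pr_Wy)$, and define $t$ by the four cases of \eqref{cutoff}.

\begin{proposition}\label{CM local}
Let $T$ be a self-dual lattice in $W\perp\BV'$, and let $\fa=\OO_Ky_0$ be a lattice in $W$. Then
\begin{equation*}
 e\sum_{\sigma'\in\{\sigma,\bar\sigma\}}\bigl(\lambda_{\sigma'}(T)-\lambda_{\sigma'}(\fa)\bigr)=\frac{2\chi}{N-\chi}-2d-o(y_0)-\int_T\min\{o(y),t\}\dd y.
\end{equation*}
\end{proposition}
\begin{proof}
We compute $\lambda_\sigma(\fa)$, obtain the identity with an unknown truncation, and find the truncation from one lattice. We take $z=z_\sigma=e_\sigma y_0$.

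\smallskip
\noindent\textbf{Step 1.} Let $k/\Q_p$ be a finite extension with an embedding $\sigma$ in $C$. Let $\Xi_k$ be obtained from $k\otimes B^+$ by multiplying the $\sigma$-component by $\xi^{-1}$, and take $z=e_\sigma$. Identify the dual of a lattice $S\subset k$ with its trace dual $S^*\subset k$. Proposition~\ref{integral formula} and Corollary~\ref{no cutoff} give
\begin{equation}\label{LT value}
 \lambda(S)=\frac1{p-1}-\int_{S^*}\nu(\sigma y)\dd y,\qquad\lambda(\OO_k)=\frac1{p-1}+\nu(\fd_{k/\Q_p})-\frac1{e_k(N_k-1)},
\end{equation}
where $e_k$ and $N_k$ are the ramification index and residue cardinality of $k$.

If $K$ is split, then $(\fa,\Xi_\sigma)$ is the sum of $(\OO_{K_0},\Xi_{K_0})$ and a pair with zero residues. Thus $\lambda_\sigma(\fa)=\lambda(\OO_{K_0})$. If $K$ is a field, let $m_0$ generate $M(\OO_{K_0})$ over $\OO_{K_0}\otimes\Ai$. Since $\Xi_\sigma=\Xi_K^2\,\Xi_{K_0}^{-1}y_0$, Lemma~\ref{tensor lemma} gives $M(\fa)=m_0^{-1}M(\OO_K)^2y_0$. Taking $\sigma$-components, we see that
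\begin{equation}\label{multiplicative}
 \res_0(m_0^{-1}m_1m_2y_0)=\res_0(m_1)\res_0(m_2)/\res_0(m_0).
\end{equation}
Hence $\lambda_\sigma(\fa)=2\lambda(\OO_K)-\lambda(\OO_{K_0})$. In all three cases, \eqref{LT value} now yields
\begin{equation}\label{maximal value}
 e\Bigl(\lambda_\sigma(\fa)-\frac1{p-1}\Bigr)=\delta+d-\frac\chi{N-\chi}.
\end{equation}

\smallskip
\noindent\textbf{Step 2.} If $\pr_Wy=sy_0$, then $(y,z_\sigma)=\sigma(\bar s\,\tilde q(y_0))$. Therefore
\begin{equation}\label{period valuation}
 e\,\nu((y,z_\sigma))+e\,\nu((y,z_{\bar\sigma}))=o(y)+o(y_0)-2\delta.
\end{equation}
Suppose that $K$ is split. The factor $W_1$ of $W$ selected by $\sigma$ is a direct summand carrying the lattice $\Xi_{K_0}$. So $\rho(T)\le\rho(T\cap W_1)=-\infty$ by Corollary~\ref{no cutoff}, and likewise for $\bar\sigma$. The assertion follows from Proposition~\ref{integral formula}, \eqref{maximal value} and \eqref{period valuation}.

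Suppose from now on that $K$ is a field. The two terms on the left of \eqref{period valuation} are equal, and Theorem~\ref{local theorem} gives
\begin{equation}\label{unknown cutoff}
 2e\bigl(\lambda_\sigma(T)-\lambda_\sigma(\fa)\bigr)=\frac{2\chi}{N-\chi}-2d-o(y_0)-\int_T\min\{o(y),t'\}\dd y,
\end{equation}
with $t'=2e\tau-o(y_0)+2\delta$. The number $t'$ does not depend on $T$ or $\BV'$. It does not depend on $y_0$ either, since multiplying $z$ by $c$ adds $\nu(c)$ to $\tau$. The integral is strictly increasing in $t'$, because $\{o\ge s\}$ has positive measure for every real $s$. So it is enough to check \eqref{unknown cutoff} with $t'=t$ for one choice of $y_0$ and $T$.

\smallskip
\noindent\textbf{Step 3.} Put $j=1$ in the odd inert case, and $j=0$ otherwise. Choose $y_0$ with $o(y_0)=-d-j$, and put $\beta=\tilde q(y_0)$. We identify
\begin{equation*}
 K\otimes_{K_0}K\simeq W\oplus K,\qquad s_1\otimes s_2\longmapsto(s_1s_2y_0,\ s_1\bar s_2),
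\end{equation*}
and extend $\tilde q$ to the orthogonal sum by $-\beta s\bar s$ on the second summand. The lattice $\Xi_K\otimes\Xi_K\otimes\Xi_{K_0}^{-1}$, with tensor products over $K_0\otimes B^+$, corresponds to $\Xi_\sigma\oplus K_{B^+}$. So this space is an enlargement of $W$, and $z_\sigma=e_\sigma\otimes e_\sigma$. Put
\begin{equation*}
 S=\OO_{K_0}+\varpi^j\OO_K,\qquad T=\OO_K\otimes_{\OO_{K_0}}S.
\end{equation*}
Direct calculation gives
\begin{equation*}
 \tilde q(s_1\otimes s_2+s_1'\otimes s_2')=\beta\,(s_1\bar s_1'-\bar s_1s_1')(s_2\bar s_2'-\bar s_2s_2').
\end{equation*}
Thus $(T,\tilde q)$ is $M_2(\OO_{K_0})$ with the determinant form multiplied by an element of valuation $\ord\beta+d+j=-\delta$. It follows that $T$ is self-dual for $Q$. Also $\pr_WT=\fa$, so $o\ge-d-j\ge t$ on $T$. With $t'=t$, the right side of \eqref{unknown cutoff} is therefore
\begin{equation}\label{right side}
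 \frac{2\chi}{N-\chi}-d+j-t=\begin{cases}0,&j=0,\\2N/(N+1),&j=1.\end{cases}
\end{equation}

On the other side, $M(T)=m_0^{-1}M(\OO_K)\otimes_{\OO_{K_0}\otimes\Ai}M(S)$ by Lemma~\ref{tensor lemma}. Residues multiply as in \eqref{multiplicative}, so $\lambda_\sigma(T)-\lambda_\sigma(\fa)=\lambda(S)-\lambda(\OO_K)$. This is zero for $j=0$. For $j=1$, the lattice $S^*$ lies in $\varpi^{-1}\OO_K^*$ and contains $\OO_K^*$ with index $N$, where $\OO_K^*$ is the trace dual. Then \eqref{LT value} gives
\begin{equation*}
 e\bigl(\lambda(S)-\lambda(\OO_K)\bigr)=\Bigl(1-\frac1N\Bigr)\Bigl(1+\frac1{N^2-1}\Bigr)=\frac N{N+1}.
\end{equation*}
In both cases the left side of \eqref{unknown cutoff} equals \eqref{right side}. Hence $t'=t$, for $\sigma$ and equally for $\bar\sigma$.
\end{proof}

\section{Hodge line bundles}\label{global section}

Here we connect the invariant $\lambda$ with arithmetic degrees. We define $\LL$ for a general lattice, check that it agrees with the line bundle of \cite{Guo}, and compute the degree of a reference line attached to an $\OO_K$-lattice.

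For an abelian scheme $A$, let $\BD(A)$ be its first de Rham homology, with Hodge filtration $\Fil A$ and quotient $\Lie A$. For a metrized line bundle over $\OO_k$, we put $\deg=\widehat{\deg}/[k:\Q]$.

\subsection{The line bundle for an arbitrary lattice}\label{bundle subsection}

A height involves only one fiber of $\LL$, so we describe the bundle fiber by fiber. Fix a CM type $\Phi\ni\iota$ and an abelian variety $A_0$ of type $(\OO_E,\Phi)$. An algebraic point $x$ gives $V$ a Hodge structure of weight zero with $V^{1,-1}=z_x$. A totally positive definite Hermitian space $V'$, possibly zero, is given type $(0,0)$. For an $\OO_E$-lattice $T\subset V\perp V'$, there is an abelian variety $A_T$ over $\overline\Q$ with
\begin{equation*}
 H_1(A_T,\Z)=T\otimes_{\OO_E}H_1(A_0,\Z).
\end{equation*}
Put $V_{\mathrm{dR}}=\Hom_E(\BD(A_0),\BD(A_{\Lambda_x}))$. The polarizations carry the form $\Tr_{E/\Q}\langle\ ,\ \rangle$ to a bilinear form $(\ ,\ )$ on $V_{\mathrm{dR}}$. The fiber of the tautological bundle and its inverse are
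\begin{equation*}
 L_x=\Fil^1V_{\mathrm{dR}},\qquad L_x^{-1}=V_{\mathrm{dR}}/\Fil^0V_{\mathrm{dR}}=\Hom_E(\Fil A_0,\Lie A_T),
\end{equation*}
for any $T$. At each complex embedding we use the tautological metric $\|s\|^2=|(s,\bar s)|$.

Now fix $\overline\Q\to C=\C_p$, and assume that $A_{\Lambda_x}$ has good reduction over $\OO_C$. This always holds if $x$ is special. Using the abelian schemes over $\OO_C$, put
\begin{equation*}
 I(T)=\operatorname{im}\bigl(\Hom_{\OO_E\otimes\OO_C}(\BD(A_0),\BD(A_T))\longrightarrow L_x^{-1}\otimes C\bigr).
\end{equation*}
Following the method of \cite[Section~4]{AGHMP}, we enlarge $\Lambda_x$ to a lattice which is self-dual at $p$. Precisely, choose $\Lambda^\diamond\subset V\perp V'$ with
\begin{equation}\label{diamond}
 q(\Lambda^\diamond_p)\subset\OO_{F,p},\qquad(\Lambda_p^\diamond)^\#=\Lambda_p^\diamond,\qquad\Lambda_p^\diamond\cap V_p=\Lambda_{x,p}.
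\end{equation}
Such a lattice exists. By weak approximation we can take $V'_p\simeq(V_p,-q)$, and then take for $\Lambda_p^\diamond$ the pairs $(y,y')\in\Lambda_{x,p}^\#\times\Lambda_{x,p}^\#$ with $y-y'\in\Lambda_{x,p}$. For almost all $p$ one can simply take $\Lambda^\diamond=\Lambda_x$. By duality, \eqref{diamond} implies $\pr_V\Lambda_p^\diamond=\Lambda_{x,p}^\#$. We define the integral structure by
\begin{equation}\label{bundle definition}
 \mathcal L_x^{-1}\otimes\OO_C=I(\fd_{E/F}\Lambda^\diamond).
\end{equation}
The factor $\fd_{E/F}$ adds the constant $\log d_{E/F}$ to the height. It is there to match the normalization of \cite{Guo}.

Let $\Xi=V_{\mathrm{dR}}\otimes B^+$, viewed in $V_p\otimes B_{\mathrm{dR}}$ by the de Rham comparison. Choose a generator $\delta_F$ of $\fd_{F/\Q}\otimes\Z_p$, and put
\begin{equation}\label{local form}
 Q=\Tr_{F_p/\Q_p}(\delta_F^{-1}q).
\end{equation}
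Then $(V_p,Q,\Xi)$ is as in Theorem~\ref{local theorem}, and $\Lambda_p^\diamond$ is a self-dual lattice in an enlargement.

\begin{lemma}\label{dictionary}
There is an isomorphism $L_x^{-1}\otimes C\simeq C$ which carries $I(T)$ to $\{c:\nu(c)\ge\lambda(T_p)\}$ for every $T$. In particular, \eqref{bundle definition} does not depend on $V'$ or $\Lambda^\diamond$.
\end{lemma}
\begin{proof}
Let $A$ be an abelian variety with good reduction over a $p$-adic field. The module of the pair $(T_pA,\BD(A)\otimes B^+)$ is dual to the first $A_{\inf}$-cohomology of $A$. Its reduction modulo $\xi$, as a lattice in $\BD(A)\otimes C$, is the de Rham homology of the abelian scheme over $\OO_C$. See \cite[Theorem~1.8]{BMS} and \cite[Theorem~8.7 and its proof]{CK}. By Lemma~\ref{tensor lemma},
\begin{equation}\label{de Rham lattice}
 M(T_p)/\xi=\Hom_{\OO_E\otimes\OO_C}(\BD(A_0),\BD(A_T)).
\end{equation}
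We have $V_p\otimes B^+=\Fil^0(V_{\mathrm{dR}}\otimes B_{\mathrm{dR}})$. Hence the map $m\mapsto\theta(\mu m)$ from $\Xi/\xi\Xi=V_{\mathrm{dR}}\otimes C$ to $Cz$ has kernel $\Fil^0$. This gives the isomorphism. Finally, $(y,z)$ depends only on $\pr_Vy$. So Theorem~\ref{local theorem} expresses $\lambda(\Lambda_p^\diamond)$ as an integral over $\Lambda_{x,p}^\#$ in which no choice appears.
\end{proof}

\subsection{Comparison with the integral model}

\begin{proposition}\label{RSZ comparison}
Suppose that $E/F$ satisfies the hypotheses of \cite[Section~2.1]{Guo}, and that $\Lambda^\vee$ is the standard lattice. Then $\LL_x$ is the fiber of the metrized line bundle of \cite[Section~3.1]{Guo}.
\end{proposition}
\begin{proof}
The archimedean metrics agree by definition. The point of the integral model above $x$ is $(A_0,A_{\Lambda_x^\vee})$. We show that both integral structures equal $I(\Lambda_x^\vee)$.

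\smallskip
\noindent\textbf{Step 1.} Let $(\mathcal A_0,\mathcal A)$ be the universal pair, and let $J$ be the Eisenstein ideal of $\Phi$, so that $\Fil\mathcal A_0=J\,\BD(\mathcal A_0)$. Guo's inverse Hodge bundle is $\Hom(\Fil\mathcal A_0,\mathcal I)$, where $\mathcal I=J\Lie\mathcal A$. At an unramified place, $\mathcal I$ is the line bundle written $(J_{\mathfrak A_v}\Lie\mathcal A)_1$ there. At a ramified place it is the image of $\varpi_{E_v}\otimes1-1\otimes\varpi_{E_v}$ on the relevant factor of $\Lie\mathcal A$.

In the almost modular case Guo uses $\mathcal I^{\vee\vee}$, but $\mathcal I$ is already invertible. Indeed, the operator has generic rank one, so its image is invertible wherever it does not vanish. On the local model it vanishes only at the point where the Hodge filtration is the image of $\varpi_{E_v}$. At that point the image is free by the proof of \cite[Lemma~3.13]{Guo}.

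The ideal $J$ is locally principal, and $\BD(\mathcal A_0)$ is locally free of rank one over $\OO_E\otimes\OO$. So restriction maps $\Hom_{\OO_E}(\BD(\mathcal A_0),\BD(\mathcal A))$ onto the line bundle $\Hom(\Fil\mathcal A_0,\mathcal I)$. Its fiber at $x$ is therefore $I(\Lambda_x^\vee)$.

\smallskip
\noindent\textbf{Step 2.} By \eqref{de Rham lattice}, it remains to show that the projection $M(\fd_{E/F}\Lambda_v^\diamond)\to M(\Lambda_{x,v}^\vee)$ is surjective for each place $v\mid p$ of $F$. The lattice $\fd_{E/F}\Lambda_v^\diamond$ is the fiber product of its projections $\Lambda_{x,v}^\vee\subset V_v$ and $T'\subset V'_v$ over their common quotient $R=\Lambda_{x,v}^\vee/\fd_{E/F}\Lambda_{x,v}$. We have $M(T')=T'_\Ai$. By \eqref{module description}, an element $m\in M(\Lambda_{x,v}^\vee)$ lifts as soon as its image $\bar m\in R\otimes\Ai[1/\mu]$ comes from $R\otimes\Ai$.

The module $R$ vanishes except in the almost modular case. There $\Lambda^\vee_{x,v}$ is the orthogonal sum of a $\varpi_{E_v}$-modular lattice and a line of unit norm. So $R$ is the residue field of $F_v$, and $q$ modulo $\varpi_v$ is a unit times the square of the map to $R$. By \eqref{holomorphy}, $q(m)\in\OO_{F_v}\otimes\Ai$. Hence $\bar m^2\in R\otimes\OO^\flat$. This ring is a product of valuation rings, so $\bar m\in R\otimes\OO^\flat$, as required.
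\end{proof}

\subsection{The degree for a maximal order}

Let $x$ be special, and put $g=[K_0:\Q]$. Let $\kappa:K\to\overline\Q$ be the character through which $K$ acts on $L_x^{-1}$. Fix an $\OO_K$-lattice $\fa\subset W$, and let $\fn$ be the fractional ideal of $K_0$ generated by $q_K(\fa)$. Put $A_1=\OO_K\otimes_{\OO_E}A_0$, and define $A_2$ by $H_1(A_2,\Z)=\fa\otimes_{\OO_K}H_1(A_1,\Z)$. Both have multiplication by $\OO_K$, and their CM types have the form $\Phi_1=\Psi\cup\{\bar\kappa\}$ and $\Phi_2=\Psi\cup\{\kappa\}$. Over the integers of a large number field $k$, put
\begin{equation*}
 \BH=\Hom_{\OO_K\otimes\OO_k}(\BD(A_1),\BD(A_2)).
\end{equation*}
A superscript $\phi$ will denote base change along $\phi\otimes1:\OO_K\otimes\OO_k\to\OO_k$. The line bundle $\BH^\kappa$ is the image of $\BH$ in $L_x^{-1}$. Let $\LL_\fa$ be its inverse, with the tautological metric. By the proof of Lemma~\ref{dictionary}, its inverse has valuation $\lambda(\fa_p)$ at each $p$-adic embedding.

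The next statement is a form of the averaged Colmez formula. An equivalent version appears in \cite[Section~1.2]{GZ}. We deduce it from \cite{YZ} in order to fix the constants.

\begin{proposition}\label{maximal order}
We have $\displaystyle 2g\deg\LL_\fa=-2\frac{L_f'(0,\eta_K)}{L_f(0,\eta_K)}+\log\Nm\fn$.
\end{proposition}
\begin{proof}
For $\phi$ in the CM type of $A$, Yuan and Zhang consider the line bundle
\begin{equation*}
 \mathcal N(A,\phi)=((\Lie A)^\vee)^\phi\otimes(\Fil A)^{\bar\phi},\qquad\|\alpha\otimes\beta\|=|\bar\alpha(\beta)|.
\end{equation*}
Their averaged formula and its reduction to a nearby pair of CM types \cite[Theorem~1.1 and Corollary~2.6]{YZ} give
\begin{equation}\label{YZ formula}
 g\deg\bigl(\overline{\mathcal N}(A_1,\bar\kappa)\otimes\overline{\mathcal N}(A_2,\kappa)\bigr)=-2\frac{L_f'(0,\eta_K)}{L_f(0,\eta_K)}-\log d_{K/K_0}.
\end{equation}
On the generic fiber, the line on the left is $(\BH^\kappa)^{-1}\otimes\BH^{\bar\kappa}$. At a complex embedding, $s^{-1}\otimes\bar s$ has norm one for $0\ne s\in\BH^\kappa_\C$. The metric is therefore the one induced by $|(s,\bar s)|$ on the two factors.

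At a finite place, write $\OO_K\otimes\OO_C=\OO_C[X]/\prod_\phi(X-x_\phi)$. The module $\BD(A_i)$ is free of rank one over this ring, and $\Fil A_i=\prod_{\phi\in\Phi_i}(X-x_\phi)\BD(A_i)$. The module $((\Lie A_2)^\vee)^\kappa$ is dual to the $\kappa$-eigenmodule of $\Lie A_2$, which is $\prod_{\phi\in\Psi}(X-x_\phi)\Lie A_2$. Consequently,
\begin{equation*}
 (\Fil A_1)^\kappa=\prod_{\phi\in\Phi_1}(x_\kappa-x_\phi)\,\BD(A_1)^\kappa,\qquad((\Lie A_2)^\vee)^\kappa=\prod_{\phi\in\Psi}(x_\kappa-x_\phi)^{-1}\,(\BD(A_2)^\kappa)^{-1}.
\end{equation*}
Their product is $(x_\kappa-x_{\bar\kappa})(\BH^\kappa)^{-1}$, and $x_\kappa-x_{\bar\kappa}$ generates $\kappa(\fd_{K/K_0})\OO_C$. By symmetry, the other two factors multiply to $\kappa(\fd_{K/K_0})\BH^{\bar\kappa}$.

The $K$-Hermitian form identifies $\fa$, conjugate-linearly, with $\Hom_{\OO_K}(\fa,\fn\OO_K)$. By Lemma~\ref{tensor lemma} and \eqref{de Rham lattice}, it induces an isomorphism $\BH^\kappa\otimes\BH^{\bar\kappa}\simeq\kappa(\fn)\OO_k$, which is isometric at infinity. So the line bundle in \eqref{YZ formula} is $\kappa(\fd_{K/K_0}^2\fn)\,\LL_\fa^{\otimes2}$. The left side of \eqref{YZ formula} thus equals $2g\deg\LL_\fa-\log d_{K/K_0}-\log\Nm\fn$.
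\end{proof}

\section{Comparison of the two heights}\label{comparison section}

The lines $\LL_x$ and $\LL_\fa$ have the same generic fiber and the same archimedean metrics. Proposition~\ref{CM local} measures their difference at each finite place. We first rewrite the local terms and then sum them.

\subsection{Explicit local terms}

Let $u\mid p$ be a place of $K_0$, and put $W_u=W\otimes_{K_0}K_{0,u}$. If $u$ is nonsplit and $i\ge0$ is a value of $o_u$, put
\begin{equation*}
 \fa_i=\{y\in W_u:o_u(y)\ge i\},\qquad\varepsilon_i=1-[\fa_i:\fa_i\cap\Lambda_{x,p}]^{-1}.
\end{equation*}
Then $\varepsilon_i=0$ for large $i$.

\begin{lemma}\label{explicit terms}
\begin{enumerate}[(1)]
\item At a nonsplit place,
\begin{equation*}
 a_u(x)=\begin{cases}
 \dfrac{2N_u}{N_u+1}\,\varepsilon_0+2(\varepsilon_2+\varepsilon_4+\cdots),&u\text{ inert and even},\\[3mm]
 \dfrac{N_u-1}{N_u+1}+2(\varepsilon_1+\varepsilon_3+\cdots),&u\text{ inert and odd},\\[3mm]
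 \varepsilon_0+\varepsilon_1+\varepsilon_2+\cdots,&u\text{ ramified}.
 \end{cases}
\end{equation*}
\item At any place, if $W_u\cap\Lambda_{x,p}=\OO_{K,u}\,y_0$ with $c=o_u(y_0)\ge0$, then $a_u(x)=\alpha_u(c)$, as defined by \eqref{NT function}. In particular, $a_u(x)=0$ for almost all $u$.
\end{enumerate}
\end{lemma}
\begin{proof}
The dual of $\OO_{K,u}\,y_0$ in $W_u$ is $\fd_{K/F}^{-1}\,q_K(y_0)^{-1}y_0$. On a generator of this dual, $o_u$ takes the value $-o_u(y_0)-d_u$. At a nonsplit place, it follows that the subgroup $\{o_u\ge-i-d_u\}$ of $\Lambda_{x,p}^\#$ is $(\Lambda_{x,p}+\fa_i)^\#$. Its complement has volume $\varepsilon_i$. Part (1) now follows from
\begin{equation*}
 -\int\min\{o_u(y),t_u\}\dd y=-t_u+\int_{-\infty}^{t_u}\vol\{o_u<s\}\dd s.
\end{equation*}

For (2) at a nonsplit place, $\varepsilon_i=1-N_u^{i-c}$ for $i\le c$, and $\varepsilon_i=0$ for $i>c$. The geometric sums in (1) give $c-2N_u(1-N_u^{-c})/(N_u^2-1)$ in both inert cases, and $c-(1-N_u^{-c})/(N_u-1)$ in the ramified case. At a split place, $\Lambda_{x,p}^\#$ projects onto the dual of $\OO_{K,u}\,y_0$. The mean of $o_u$ is then $-c+2/(N_u-1)$, so $a_u(x)=c$. The hypothesis of (2) holds with $c=0$ for almost all $u$.
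\end{proof}

\subsection{Proofs of the main theorems}\label{proof subsection}

\begin{proof}[Proof of Theorem~\ref{main theorem}]
Let $\LL'_x$ be defined like $\LL_x$, but without the factor $\fd_{E/F}$ in \eqref{bundle definition}. Then
\begin{equation}\label{untwist}
 h_{\LL}(x)=\frac{2g}{[K:E]}\deg\LL'_x+\log d_{E/F}.
\end{equation}
Fix an embedding $j:\overline\Q\to C$. Put $\sigma=j\circ\kappa$, and let $u$ be the place of $K_0$ that it induces. In the de Rham realization of $W$, the $\kappa$-eigenline has degree $-1$, the $\bar\kappa$-eigenline has degree $1$, and the other eigenlines have degree $0$. The complement of $W$ has type $(0,0)$. Hence $(V_p,Q,\Xi)$ is an enlargement of $(W_u,\Xi_\sigma)$, where $\tilde q=\delta_F^{-1}q_K$ by \eqref{local form}. The function $o$ of Proposition~\ref{CM local} is $o_u$.

Let $o_u(\fa)=\ord_u(\fd_{K_0/F}\fn)$ be the value of $o_u$ on a generator of $\fa_u$. As $j$ varies, $\sigma$ runs evenly over the $2g$ embeddings of $K$ in $C$. Those inducing $u$ form $[K_{0,u}:\Q_p]$ conjugate pairs. Lemma~\ref{dictionary}, Proposition~\ref{CM local} and the equality $\pr_V\Lambda_p^\diamond=\Lambda_{x,p}^\#$ give
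\begin{equation*}
 \begin{aligned}
 2g(\deg\LL'_x-\deg\LL_\fa)&=\sum_p\sum_{\sigma:K\to\C_p}\bigl(\lambda_\sigma(\Lambda_p^\diamond)-\lambda_\sigma(\fa_p)\bigr)\log p\\
 &=\sum_u\bigl(a_u(x)-d_u-o_u(\fa)\bigr)\log N_u\\
 &=\sum_ua_u(x)\log N_u-\log(d_{K/K_0}\,d_{K_0/F}\Nm\fn).
 \end{aligned}
\end{equation*}
The sums are finite by Lemma~\ref{explicit terms}. Adding Proposition~\ref{maximal order} cancels $\Nm\fn$:
\begin{equation}\label{untwisted formula}
 2g\deg\LL'_x=-2\frac{L_f'(0,\eta_K)}{L_f(0,\eta_K)}-\log(d_{K/K_0}d_{K_0/F})+\sum_ua_u(x)\log N_u.
\end{equation}
With \eqref{untwist}, this is the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{small corollary}]
For $K=E$ the discriminants in Theorem~\ref{main theorem} cancel, and Lemma~\ref{explicit terms}(2) applies at every place.
\end{proof}

To recover \cite[Theorem~1.1]{Guo}, note that all points of Guo's cycle have the same integers $c_v$. At a ramified place, $\varpi_{E_v}\Lambda_v\subset\Lambda_v^\vee\subset\Lambda_v$, and $\varpi_{E_v}\Lambda_v$ consists of the vectors of $\Lambda_v^\vee$ whose norm is not a unit. If a generator of $W_v\cap\Lambda_v^\vee$ has norm of valuation $r_v$, it follows that $c_v=\max\{r_v-1,0\}$. This is Guo's definition of $c_v$.

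\begin{proof}[Proof of Theorem~\ref{GSpin theorem}]
We first recall the integral structure. Choose $\Lambda^\diamond\subset V\perp V'$ as in \eqref{diamond}, with $V'$ a positive definite quadratic space. Let $A^\diamond$ be the Kuga--Satake abelian variety whose homology is the Clifford algebra of $\Lambda^\diamond$. Left multiplication embeds $V\perp V'$ in $\End(H_1(A^\diamond,\Q))$ as a Hodge structure. At a $p$-adic embedding, $\omega_x\otimes\OO_C$ is the intersection of $L_x\otimes C$ with $\End(\BD(A^\diamond))$, where $L_x=\Fil^1V_{\mathrm{dR}}$.

Let $\kappa$ and $\fa$ be as before. Choose any $A_1$ with multiplication by $\OO_K$ whose CM type contains $\bar\kappa$, and define $A_2$ as before. Then $W=\Hom_K(H_1(A_1,\Q),H_1(A_2,\Q))$ as a Hodge structure. Hodge classes on abelian varieties over $\overline\Q$ are absolute Hodge \cite[Theorem~2.11]{Del}, and their realizations correspond under the $p$-adic de Rham comparison \cite[Theorem~0.3]{Bla}. So the line $L_x$, its archimedean metrics and the lattices $\Xi$ may be computed from $(A_1,A_2)$. In particular, Proposition~\ref{maximal order} applies.

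Put $\overline M=M(\Lambda_p^\diamond)/\xi$. It carries a perfect form and maps to $\End(\BD(A^\diamond))$, where $mm'+m'm=(m,m')$. If $m\in\overline M$ is primitive, some $m'$ has $(m,m')=1$, so $m$ is also primitive as an endomorphism. Thus $\omega_x\otimes\OO_C=(L_x\otimes C)\cap\overline M$. By self-duality, its inverse is the image of $\overline M$ in $L_x^{-1}\otimes C$, which has valuation $\lambda(\Lambda_p^\diamond)$. The proof of \eqref{untwisted formula} now applies to $\overline\omega_x$, with $F=\Q$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Northcott}]
Since $[K:E]\le n+1$, the degree $g$ is bounded. Implied constants below depend only on $E$ and $n$. We bound the global and local parts of Theorem~\ref{main theorem} from below.

For the global part we follow Colmez \cite{Col}. Put $\mathfrak f=d_{K/K_0}d_{K_0/\Q}$, and let $G(s)$ be the logarithmic derivative of the completed $L$-function of $\eta_K$, including the factor $\mathfrak f^{s/2}$. Then $G(0)=-G(1)$, and $G(s)=\sum_\varrho\operatorname{Re}(s-\varrho)^{-1}$ for $s\ge1$, the sum being over the nontrivial zeros. The zeros $\varrho$ and $1-\bar\varrho$, with imaginary part $\gamma$, together contribute at least $1/(1+\gamma^2)$ to $G(1)$ and at most $3/(1+\gamma^2)$ to $G(2)$. Hence
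\begin{equation*}
 -2\frac{L_f'(0,\eta_K)}{L_f(0,\eta_K)}-\log\mathfrak f=2G(1)+O(1)\ge\frac23G(2)-O(1)=\frac13\log\mathfrak f-O(1).
\end{equation*}

For the local part, let $\fa$ be the largest $\OO_K$-lattice in $W\cap\Lambda_x$, and put $c_u=o_u(\fa)$. Its dual $\fa^\#$ is the $\OO_K$-span of $\pr_W\Lambda_x^\#$, and $o_u(\fa^\#)=-c_u-d_u$. From $\fa\subset\fa^\#$ we get $c_u\ge-d_u/2$. So $c_u$ is bounded below, and $c_u\ge0$ for odd $p$. For a place $w\mid u$ of $K$, of absolute ramification index $e_w$, measure $\ord_w$ relative to $\fa^\#$. Some vector of $\Lambda_{x,p}^\#$ has order zero, so the subgroup $\{\ord_w>ie_w\}$ has index at least $p^{i+1}$. The mean of $\ord_w$ is therefore at most $e_w/(p-1)$, and \eqref{local term} gives
\begin{equation*}
 a_u(x)\ge c_u-\frac{2g+2}{p-1}.
\end{equation*}
If $c_u=0$, then $a_u(x)\ge0$ by Lemma~\ref{explicit terms}; at a split place, $\fa_u=\fa_u^\#$ forces $W_u\cap\Lambda_{x,p}=\fa_u$. Thus $a_u(x)\ge c_u/2$ whenever $p>4g+4$. Altogether,
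\begin{equation*}
 [K:E]\,h_{\LL}(x)\ge\frac13\log\mathfrak f+\frac12\sum_uc_u\log N_u-O(1).
\end{equation*}

A bound on the height thus leaves finitely many fields $K$, since $d_{K/\Q}\le\mathfrak f^2$, and finitely many ideals $\fn$. It therefore leaves finitely many isometry classes $(\fa,q_K)$. The genus of $\Lambda$ has finitely many classes. The isometric embeddings of $\fa$ in a given $\Lambda_x$ form finitely many orbits under the unitary group of $\Lambda_x$, by \cite[Theorem~6.9]{BHC}. Such an embedding determines $z_x$ as the unique negative eigenline of $K$.
\end{proof}

\begin{remark}
The modular curve gives a check in which $W\cap\Lambda_x$ is not stable under $\OO_K$. Take for $\Lambda$ the trace-zero matrices in $M_2(\Z)$, with $q=\det$. Let $x$ correspond to an elliptic curve whose order has conductor of $p$-adic valuation $c$. Locally $W\cap\Lambda_x$ is this order, with a unit multiple of the norm form. For nonsplit $p$ we get $\varepsilon_i=1-p^{\lfloor i/2\rfloor-c}$ for $i\le2c$. For split $p$ the mean of $o_p$ is $-2c+2/(p-1)$. In each case $a_p(x)=2\alpha_p(c)$. Since $\omega$ is the square of the Hodge bundle of the elliptic curve, Theorem~\ref{GSpin theorem} says that the Faltings height exceeds its value for $\OO_K$ by $\frac12\sum_p\alpha_p(c)\log p$. This is the formula of \cite{NT}.
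\end{remark}

\end{document}
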